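\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Per}{\operatorname{Per}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{De Giorgi's conjecture and a sharp maximum principle\\ for the non-local Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain a criterion for the validity of the Ginzburg--Landau bound $|u|\le 1$ for the non-local Gross--Pitaevskii equation with a repulsive isotropic interaction: it holds for all bounded entire solutions if and only if the chemical potential does not exceed an explicit threshold. We also prove De Giorgi's conjecture for this equation in Savin's form: in dimensions $n\le 8$, every monotone solution with limits $\pm1$ is planar. No smallness of the interaction range or of the chemical potential is assumed. Up to the threshold, the condition on the limits can be dropped when $n\le3$, and Gibbons' conjecture holds in every dimension. The proofs rest on the positivity of the fundamental solution for the linearization at the constant state.
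\end{abstract}

\section{Introduction and main results}

\paragraph{Introduction} This paper is devoted to the bounded entire solutions of the non-local Gross--Pitaevskii equation
\begin{equation}\label{GP}
\Delta u+\mu u\,\big(1-w*|u|^2\big)=0,\qquad x\in\R^n,\quad n\ge2,
\end{equation}
where $\mu>0$ and the interaction $w$ is {\it repulsive}, that is, non-negative. The function $\sqrt\mu\,u$ describes an infinite Bose gas with chemical potential $\mu$, see \cite{LN} and the references there. For the contact interaction $w=\delta_0$, equation (\ref{GP}) reduces to
\begin{equation}\label{AC}
\Delta u+\mu u(1-|u|^2)=0,
\end{equation}
which is the Ginzburg--Landau equation for complex $u$ and the Allen--Cahn equation for real $u$.

The theory of (\ref{AC}) starts from the bound $|u|\le1$, valid for all entire solutions \cite{BMR,F98}. Its best known problem is the conjecture of De Giorgi \cite{DG} that {\it monotone} real solutions are one-dimensional when $n\le8$. It was proved for $n=2$ in \cite{GG}, for $n=3$ in \cite{AC}, and by Savin \cite{S09} for $n\le8$ when $u\to\pm1$ in the direction of monotonicity (see also \cite{W}). It fails for $n\ge9$ \cite{DKW}. Recent preprints announce that Savin's condition on the limits can be removed, see \cite{F26,OA}. If the limits are uniform, the symmetry holds in all dimensions \cite{BBG,BHM,F99}; this is Gibbons' conjecture.

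For $w\ne\delta_0$ the situation is different, since repulsion destroys the comparison principle. Lewin and Nam \cite{LN} proved, for a large class of interactions, an estimate which in our normalization reads $|u|\le C(1+\mu^{n/4})$. They observed that the maximum principle argument giving $|u|\le1$ seems hard to extend to general $w$. Even on the line, the uniqueness of solitons is posed as an open problem in \cite{LL}, and their profiles may lose monotonicity \cite{LDL,LL2}. Symmetry theorems are available for several other non-local equations \cite{DSV,HRSV,S18}, but the interaction there is attractive and comparison holds from the outset. The closest result for a competing interaction is the proof of Gibbons' conjecture for a fourth order Allen--Cahn equation by Bonheure and Hamel \cite{BH}, which relies on a splitting of the differential operator. To our knowledge, neither the sharp bound nor a symmetry theorem of De Giorgi or Gibbons type was known for (\ref{GP}) with $w\neq\delta_0$.

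Our goal is to settle these questions for all isotropic repulsive interactions. We add $2\mu\,w*u$ to both sides of the equation and invert the operator $-\Delta+2\mu\,w*$. Up to an explicit value of $\mu$, this gives an {\it order-preserving} convolution equation. Such reductions were used for one-dimensional wavefronts by Fang and Zhao \cite{FZ} and by Trofimchuk, Pinto and Trofimchuk \cite{TPT}.

The order obtained in this way lives on the whole space only. In particular, the usual proof that monotone solutions minimize the energy is not available. We therefore work with barriers, as in \cite{S09}, but recover the minimality of the limit interfaces by sliding. We also replace Savin's Harnack inequality by a choice of scale in the spirit of Simon \cite{Si}.

\paragraph{Main assumptions} By a {\it solution} we always mean a bounded solution on $\R^n$. Solutions are smooth, and their derivatives are bounded in terms of $\sup|u|$.

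\medskip
\noindent{\bf(W)} $w$ is a rotation invariant Borel probability measure on $\R^n$.
\medskip

\noindent Set
$$
m(\lambda)=\int_{\R^n}e^{\lambda z_1}dw(z)\in[1,+\infty],\qquad \mu_*=\sup_{\lambda>0}\frac{\lambda^2}{2m(\lambda)}\in[0,+\infty].
$$
If $w\ne\delta_0$, the function $\lambda^2/m(\lambda)$ is upper semicontinuous and vanishes at $0$ and $+\infty$, so the supremum is attained. Hence the inequality $0<\mu\le\mu_*$ is equivalent to the condition

\medskip
\noindent{\bf(R)} $2\mu\, m(\lambda)\le\lambda^2$ for some $\lambda>0$.

\begin{example}
We have $\mu_*=+\infty$ for $w=\delta_0$, $\mu_*=1/(e\ell^2)$ for the Gaussian with covariance $\ell^2I$, and $\mu_*=1/(8\ell^2)$ for the kernel of $(1-\ell^2\Delta)^{-1}$. If $w$ has no exponential moment, then $\mu_*=0$. In these examples $\mu_*$ is the value at which the real decay rates of the linearization at $u=1$ disappear. It is an analogue of the Fisher--Widom line in the theory of liquids \cite{FW}.
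\end{example}

\paragraph{Main results: the maximum principle}

\begin{thm}\label{T1}
Assume {\bf(W)}. All complex-valued solutions of (\ref{GP}) satisfy $|u|\le1$ if and only if $\mu\le\mu_*$. For each $\mu>\mu_*$ there is a real solution, periodic in $x_1$, with $\max u>1$.
\end{thm}

\paragraph{Main results: one-dimensional symmetry} We write $x=(x',x_n)$.

\begin{thm}\label{T2}
Assume {\bf(W)} and {\bf(R)}. There is a non-decreasing function $g$, unique up to a translation, such that $g(\pm\infty)=\pm1$ and $g(x_1)$ solves (\ref{GP}). It can be taken odd, and $g'>0$. In any dimension, every real solution with $u(x',x_n)\to\pm1$ as $x_n\to\pm\infty$, uniformly in $x'$, has the form $g(x_n-t_0)$.
\end{thm}

The next theorem is our principal result. It has no restriction on $\mu$.

\begin{thm}\label{T3}
Assume {\bf(W)} and $n\le8$. Let $u$ be a real solution of (\ref{GP}) such that
\begin{equation}\label{mon}
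\partial_n u\ge0,\qquad \lim_{x_n\to\pm\infty}u(x',x_n)=\pm1\quad\mbox{for every }x'\in\R^{n-1}.
\end{equation}
Then $\mu\le\mu_*$ and $u(x)=g(e\cdot x-t_0)$ for some unit vector $e$ and some $t_0\in\R$.
\end{thm}

\begin{thm}\label{T4}
Assume {\bf(W)}, {\bf(R)} and $n\le3$. Then every real solution with $\partial_nu>0$ has the form $g(e\cdot x-t_0)$.
\end{thm}

\begin{remark}
The restriction $n\le8$ is used only in Proposition \ref{flat}. It is optimal for $w=\delta_0$ by \cite{DKW}; we do not construct counterexamples for other $w$. We also do not know whether the limits in (\ref{mon}) can be dispensed with for $4\le n\le 8$.
\end{remark}

\paragraph{An auxiliary result} Let $\cL v=-\Delta v+2\mu\,w*v$.

\begin{thm}\label{TG}
Assume {\bf(W)} and {\bf(R)}. There is a radial function $G>0$ with
$$
\int G=\frac1{2\mu},\qquad \nabla G\in L^1(\R^n),\qquad \int e^{c|x|}G\,dx<\infty\ \mbox{ for some }c>0,
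$$
which has the following property. If $F$ is bounded and continuous, then $\cL(G*F)=F$, and every bounded continuous $v$ with $\cL v\le F$ in the sense of distributions satisfies $v\le G*F$.
\end{thm}

For operators of this type on the line, the constant sign of the fundamental solution in the presence of real characteristic roots is due to \cite{TPT}. Our proof in $\R^n$ is different and uses Newton's theorem for the Yukawa potential.

The paper is organised as follows. Section \ref{S2} contains the proof of Theorem \ref{TG} and the comparison lemmas derived from it. Theorems \ref{T1}, \ref{T2}, \ref{T3} and \ref{T4} are proved in Sections \ref{S3}, \ref{S4}, \ref{S5} and \ref{S6}, respectively.

\section{Positivity of the fundamental solution}\label{S2}

\subsection{Construction of the fundamental solution}

\begin{proof}[Proof of Theorem \ref{TG}]
Take $\lambda$ from {\bf(R)}. Let $Y>0$ be the integrable, radially decreasing fundamental solution of $-\Delta+\lambda^2$. Let $j(r)$ be the mean of $e^{\lambda x_1}$ over the sphere $|x|=r$; this function is increasing.

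The mean of $Y(x-z)$ over $|z|=r$ is a radial function of $x$. It solves $(-\Delta+\lambda^2)v=0$ for $|x|\ne r$, is regular at the origin and decays at infinity. Hence it equals $j(|x|)Y(r)$ for $|x|<r$ and, by the mean value property, $j(r)Y(x)$ for $|x|>r$. In both cases it does not exceed $j(r)Y(x)$. Integration in $r$ gives $w*Y\le m(\lambda)Y$. Therefore
$$
J:=\lambda^2Y-2\mu\,w*Y\ge0,\qquad \int J=1-\frac{2\mu}{\lambda^2}<1,\qquad \cL v=(-\Delta+\lambda^2)(v-J*v).
$$
Define
\begin{equation}\label{G}
G=Y+Y*J+Y*J*J+\dots\ \ge Y>0 .
\end{equation}
Then $\int G=1/(2\mu)$, $\nabla G\in L^1$ and $\cL(G*F)=F$. If $\gamma^2<2\mu$, then
$$
\int e^{\gamma x_1}J\,dx=\frac{\lambda^2-2\mu m(\gamma)}{\lambda^2-\gamma^2}<1 .
$$
So $\int e^{\gamma x_1}G<\infty$, and the exponential moment follows by rotation invariance. Finally, if $\cL v\le F$, the maximum principle for $-\Delta+\lambda^2$ gives $v\le J*v+Y*F$. Iterating this inequality, we obtain $v\le G*F$.
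\end{proof}

\subsection{An order-preserving convolution equation}

Let $\cS$ be the set of real solutions with values in $[-1,1]$. It is invariant under rigid motions and under $u\mapsto-u$, and it is compact for locally uniform convergence of all derivatives. The constants in $\cS$ are $0$ and $\pm1$. We will use the following observation, valid for every $\mu$:

\medskip
\noindent{\bf(P)} {\it Functions $u_k\in\cS$ which are positive in a fixed, sufficiently large ball cannot tend to $0$ locally uniformly in $\R^n$.}
\medskip

\noindent Indeed, otherwise $-\Delta u_k\ge\frac\mu2u_k$ in the ball for large $k$. This is impossible if the first Dirichlet eigenvalue of the ball is less than $\mu/2$.

In the rest of this section we assume {\bf(R)}. Put
$$
f(a,b)=2b+a(1-b^2),\qquad N(u)(x)=\int f\big(u(x),u(x+z)\big)\,dw(z).
$$
For real $u$, equation (\ref{GP}) reads $\cL u=\mu N(u)$. By Theorem \ref{TG}, it is equivalent to
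\begin{equation}\label{conv}
u=Tu:=\mu\,G*N(u).
\end{equation}
Since $f_a=1-b^2$ and $f_b=2(1-ab)$ are non-negative on $[-1,1]^2$, the map $T$ preserves order among functions with values in $[-1,1]$. The derivative of $\mu N$ at such a function $u$ is the operator
$$
\cB_u\psi(x)=\mu\int\Big[\big(1-u(x+z)^2\big)\psi(x)+2\big(1-u(x)u(x+z)\big)\psi(x+z)\Big]dw(z).
$$
It is symmetric, bounded on every $L^p$, and has a non-negative kernel. If $|u|<1$ and $\psi\ge0$, then $\cB_u\psi>0$ wherever $\psi>0$. Each directional derivative $\psi$ of $u\in\cS$ satisfies $\psi=G*\cB_u\psi$.

\begin{lemma}\label{comp}
(a) If $u,v\in\cS$ and $u\le v$, then either $u<v$ everywhere or $u\equiv v$.

(b) There is $\delta\in(0,1)$ with the following property. Let $u,v\in\cS$. Suppose that, at each point where $u>v$, the values of $u$ and $v$ both lie in $[1-\delta,1]$ or both lie in $[-1,-1+\delta]$. Then $u\le v$ in $\R^n$.
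\end{lemma}

\begin{proof}
(a) If $v-u=\mu G*(N(v)-N(u))$ vanishes at one point, then $N(v)\equiv N(u)$, because $G>0$. Hence $u\equiv v$.

(b) With $v_s=v+s(u-v)$, we have
$$
(u-v)(x)\le q(x)\sup(u-v)^+,\qquad q=\int_0^1G*\cB_{v_s}1\,ds .
$$
If $u_k(0)\to1$ and $v_k(0)\to1$, then $u_k,v_k\to1$ locally uniformly, by (a) and compactness. The corresponding $q_k(0)$ then tend to $0$ by dominated convergence. The same is true near $-1$. So, for small $\delta$, we have $q\le1/2$ wherever $u>v$. This forces $\sup(u-v)^+=0$.
\end{proof}

\begin{lemma}\label{decay}
Let $\omega(r)=\sup\{1-u(x):\ u\in\cS,\ u>0\mbox{ in }B_r(x)\}$. Then $\omega(r)=O(r^{-4})$ as $r\to\infty$.
\end{lemma}

\begin{proof}
The function $\omega$ is non-increasing; denote its limit by $1-l$. Choose $u_k\in\cS$, positive in $B_k$, with $u_k(0)\to l$. A limit $v$ of the $u_k$ satisfies $v\ge l=v(0)\ge0$, and it is superharmonic by (\ref{GP}). Thus $v\equiv l$, and $l=1$ by {\bf(P)}.

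Next, $1-u=\mu G*(2-N(u))$ and $2-f(a,b)=(1-b)^2+(1-a)(1-b^2)$. If $u>0$ in $B_{2r}(x)$, then $1-u\le\omega(r)$ in $B_r(x)$. Since $G$ and $w$ have exponential moments, we get $\omega(2r)\le\frac32\omega(r)^2+Ce^{-cr}$. For large $r$ this gives $\omega(2r)\le\omega(r)/32+Ce^{-cr}$, and the estimate follows.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

\paragraph{Case I: $\mu\le\mu_*$} Let $u$ be a complex-valued solution and $\rho=|u|$. Suppose that $M=\sup\rho>1$. Kato's inequality gives
\begin{equation}\label{kato}
-\Delta\rho\le\mu\rho\,(1-w*\rho^2),
\end{equation}
that is, $\cL\rho\le\mu N(\rho)$. For $a,b\in[0,M]$ we have $2b+M(1-b^2)\le M+1/M$, and so
$$
f(a,b)=\Big(1-\frac aM\Big)2b+\frac aM\big(2b+M(1-b^2)\big)\le 2M-(1-M^{-2})\,a .
$$
Theorem \ref{TG} yields $\rho\le M-\mu(1-M^{-2})\,G*\rho$. On the other hand, (\ref{kato}) and (\ref{G}) imply $\rho\le(\lambda^2+\mu)Y*\rho\le(\lambda^2+\mu)G*\rho$. Hence $(1+c)\rho\le M$ for some $c>0$, a contradiction.

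\paragraph{Case II: $\mu>\mu_*$} We need two lemmas. The second one holds for all $\mu>0$.

\begin{lemma}\label{nec}
If $\mu>\mu_*$, there are $\varepsilon,L>0$ such that every $u\in\cS$ with $u\ge1-\varepsilon$ in a ball of radius $L$ is identically $1$.
\end{lemma}

\begin{proof}
Let $w_r$ be the restriction of $w$ to $\overline B_r$. We can fix $r$ and $\kappa<2\mu$ so that $w_r$ has mass outside the origin and
\begin{equation}\label{noroot}
\kappa\int e^{q\cdot z}dw_r(z)>|q|^2\qquad\mbox{for all }q\in\R^n .
\end{equation}
Indeed, for large $r$ the sets where (\ref{noroot}) fails are compact. As $r\uparrow\infty$ and $\kappa\uparrow2\mu$ they decrease, and their intersection is empty.

Let $\chi(x)=(1-|x|^2/p^2)_+^p$ with an integer $p>r+3$. We claim that, for large $p$,
\begin{equation}\label{test}
\Delta\chi<\kappa\,w_r*\chi\quad\mbox{in }B_p .
\end{equation}
Fix $x\in B_p$ and put $q=\nabla\log\chi(x)=-2px/(p^2-|x|^2)$. Since $\log\chi$ is concave, $\Delta\chi(x)\le|q|^2\chi(x)$. Also $p^2/(p^2-|x|^2)\le1+|q|$. Therefore, for $|z|\le r$,
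$$
\frac{\chi(x+z)}{\chi(x)}=\Big(1+\frac{q\cdot z}p-\frac{|z|^2}{p^2-|x|^2}\Big)_+^p\ge\Big(1+\frac{q\cdot z}p-\frac{r^2(1+|q|)}{p^2}\Big)_+^p .
$$
Choose $a>0$ with $w_r\{z_1\ge2a\}>0$. If $|q|\ge1$, $p\ge2r^2/a$ and $q\cdot z\ge2a|q|$, the last expression is at least $(1+a|q|/3)^3$. This proves (\ref{test}) when $|q|\ge q_0$, with $q_0$ independent of $p$. For $|q|\le q_0$ the expression tends to $e^{q\cdot z}$ uniformly as $p\to\infty$, and (\ref{test}) follows from (\ref{noroot}).

Now take $L=p+r$ and $\varepsilon\in(0,1)$ with $\mu(1-\varepsilon)(2-\varepsilon)\ge\kappa$. If $u\ge1-\varepsilon$ in $B_L$, then $v=1-u\ge0$ satisfies
$$
\Delta v=\mu u\,w*\big((1+u)v\big)\ge\kappa\,w_r*v\quad\mbox{in } B_p .
$$
Hence $\int v\,(\Delta\chi-\kappa w_r*\chi)\ge0$. The bracket is non-positive everywhere and negative in $B_p$, so $u=1$ in $B_p$. Then (\ref{GP}) gives $w*(1-u^2)=0$ in $B_p$. The support of $w$ contains a sphere of some radius $r'\in(0,r]$, so $u^2=1$, and hence $u=1$, in $B_{p+r'}$. Repeating this step, we find that $u\equiv1$.
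\end{proof}

\begin{lemma}\label{per}
For each $\ell>\pi/\sqrt\mu$ there is an odd $2\ell$-periodic solution $u_\ell(x_1)$, positive on $(0,\ell)$. If $|u_\ell|\le1$ along a sequence $\ell\to\infty$, then there is an odd non-decreasing solution $g(x_1)$ with $g(\pm\infty)=\pm1$.
\end{lemma}

\begin{proof}
Let $w_1$ be the projection of $w$ on the $x_1$-axis. As $n\ge2$, its support contains $0$. Consider
$$
I(u)=\int_{-\ell}^\ell\Big(u'^2-\mu u^2+\frac\mu2\,u^2\,(w_1*u^2)\Big)dx_1
$$
on odd $2\ell$-periodic functions of class $H^1$. The set $\{I\le0\}$ is bounded. Otherwise, after normalization in $L^2$, we would obtain a continuous limit $v\not\equiv0$ with $\int v^2(w_1*v^2)=0$, which is impossible. Also $I<0$ at small multiples of $\sin(\pi x_1/\ell)$. Thus $I$ has a non-zero minimizer $u_\ell$, and it solves (\ref{GP}). Since $I$ depends only on $|u|$, we may take $u_\ell\ge0$ on $(0,\ell)$. Then $u_\ell>0$ there, by uniqueness for linear ordinary differential equations.

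If $|u_\ell|\le1$, then $u_\ell$ is concave on $(0,\ell)$. A subsequence converges to an odd $g\in\cS$ which is non-negative and concave on $(0,\infty)$, and therefore non-decreasing. By {\bf(P)}, $g\not\equiv0$. So $g(+\infty)$ is a positive constant solution, that is, $g(+\infty)=1$.
\end{proof}

For $\mu>\mu_*$, Lemma \ref{nec} excludes such a $g$. Hence $\max u_\ell>1$ for all large $\ell$, and Theorem \ref{T1} is proved. \hfill$\square$

\section{Proof of Theorem \ref{T2}}\label{S4}

From now on {\bf(R)} is assumed, so all real solutions belong to $\cS$. Lemma \ref{per} provides $g$. We have $|g|<1$ by Lemma \ref{comp}(a), and $g'>0$ because $g'=G*\cB_gg'$.

Let $\tilde g$ be another non-decreasing profile with limits $\pm1$. By Lemma \ref{comp}(b), $\tilde g\le g(\cdot+t)$ for large $t$. Let $t_*$ be the least such $t$. If $\tilde g<g(\cdot+t_*)$, then on any fixed compact interval this inequality persists for $t$ close to $t_*$, and Lemma \ref{comp}(b) contradicts the choice of $t_*$. So the two profiles touch, and they coincide by Lemma \ref{comp}(a).

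The last assertion of Theorem \ref{T2} is a particular case of the next lemma, which will also complete the proof of Theorem \ref{T3}. We use the sliding method, as in \cite{BHM,F99}. Throughout, $\Gamma=\{u=0\}$.

\begin{lemma}\label{slide}
Let $u\in\cS$ and $\Gamma\ne\emptyset$. Suppose that there are a unit vector $e$ and a constant $C$ such that, for all $x\in\Gamma$ and $y\in\R^n$,
\begin{equation}\label{holder}
\pm(y-x)\cdot e>C\big(1+|y-x|^{1/2}\big)\quad\Longrightarrow\quad\pm u(y)>0 .
\end{equation}
Then $u(x)=g(e\cdot x-t_0)$ for some $t_0$.
\end{lemma}

\begin{proof}
Fix a unit vector $\tau$ with $\tau\cdot e>0$ and put $u_t=u(\cdot+t\tau)$. Take $\delta$ from Lemma \ref{comp} and $L$ with $\omega(L)\le\delta$. By (\ref{holder}), there is $t_1$ such that
\begin{equation}\label{far}
\pm u>0\ \mbox{ in }B_{2L}(x\pm t\tau)\qquad\mbox{for all }x\in\Gamma,\ t\ge t_1 .
\end{equation}

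We first show that $u\le u_t$ for $t\ge2t_1$. By Lemma \ref{comp}(b), it suffices to exclude a point $y$ with $u(y)>-1+\delta$ and $u_t(y)<1-\delta$. For such $y$, we have $u\ge0$ somewhere in $B_L(y)$ and $u\le0$ somewhere in $B_L(y+t\tau)$. So there is $x\in\Gamma\cap B_L(y+t'\tau)$ with $0\le t'\le t$. If $t'\ge t_1$, then (\ref{far}) gives $u<0$ in $B_L(y)$. Otherwise $t-t'\ge t_1$, and $u>0$ in $B_L(y+t\tau)$. Both conclusions are contradictory.

Let $t_*=\inf\{t>0: u\le u_s\mbox{ for all }s\ge t\}$, and suppose that $t_*>0$. Put $\Sigma=\{\dist(\cdot,\Gamma)\le L+t_*\}$. Outside $\Sigma$, for $0\le t\le t_*$, the values of $u$ and $u_t$ are within $\delta$ of the same number $\pm1$. If $\inf_\Sigma(u_{t_*}-u)>0$, then $u\le u_t$ in $\Sigma$ for $t$ slightly less than $t_*$. By Lemma \ref{comp}(b) this holds everywhere, contrary to the definition of $t_*$.

So the infimum is zero. By Lemma \ref{comp}(a), for suitable $x_k\in\Gamma$ the translates $u(x_k+\cdot)$ converge to some $v\in\cS$ with $v(\cdot+t_*\tau)\equiv v$. But $v(0)=0$, while (\ref{far}) gives $v(jt_*\tau)\ge1-\delta$ for large integers $j$. This contradiction shows that $t_*=0$.

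Thus $\partial_\tau u\ge0$ whenever $\tau\cdot e>0$, and $u$ is a non-decreasing function of $e\cdot x$. Its limits are $\pm1$ by Lemma \ref{decay}, so it is a translate of $g$.
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S5}

A solution satisfying (\ref{mon}) belongs to $\cS$, and $u(\cdot+te_n)\to1$ locally uniformly as $t\to+\infty$. So $\mu\le\mu_*$ by Lemma \ref{nec}. It remains to verify (\ref{holder}).

\subsection{Curved barriers}

The barriers consist of the profile $g$ and a corrector, as in the theory of sharp interface limits, cf.\ \cite{KS}. Let $G_1$ be the projection of $G$ on the $x_1$-axis. For $\psi\in C_b(\R)$ put $\cP\psi=G_1*\cB_g\psi$, and let
$$
F(t)=g'(t)-\mu g(t)\int (gg')(t+z_1)\,z_2^2\,dw(z).
$$
The function $F$ is bounded and Lipschitz, and $F(\pm\infty)=0$.

\begin{lemma}\label{corr}
There are $\sigma>0$ and a bounded Lipschitz function $\xi$ such that
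$$
\xi-\cP\xi=G_1*F-\sigma,\qquad \xi(\pm\infty)=-\sigma .
$$
\end{lemma}

\begin{proof}
We have $|\cP\psi|\le\|\psi\|_\infty\cP1$, $\cP1(\pm\infty)=0$ and $\|(\cP\psi)'\|_\infty\le C\|\psi\|_\infty$. So $\cP$ is compact on $C_b(\R)$. The function $\varphi=\cB_gg'$ is positive and integrable, and $G_1*\varphi=g'$. By symmetry, $\int\varphi\,\cP\psi=\int\varphi\psi$ for all $\psi$.

If $\psi=\cP\psi$, then $|\psi|\le\cP|\psi|$, and integration against $\varphi$ shows that equality holds. Hence $\psi$ is either identically zero or nowhere zero. Applying this to $\psi-cg'$, we see that $g'$ spans the kernel of $I-\cP$. By the Fredholm alternative, the range of $I-\cP$ is $\{\psi:\int\varphi\psi=0\}$. So the equation for $\xi$ is solvable with $\sigma=\int g'F/\int\varphi$. The Lipschitz bound and the limits of $\xi$ follow from the equation.

Finally, {\bf(R)} and the inequality $m(\lambda)\ge1+\frac{\lambda^2}2\int z_1^2\,dw$ give $\mu\int z_2^2\,dw<1$. By the Cauchy--Schwarz inequality,
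$$
\int g'F\ge\int g'^2-\mu\int z_2^2\,dw\int(gg')^2>0 .\qedhere
$$
\end{proof}

\begin{lemma}\label{barrier}
For each $\Lambda\ge1$ there is $R_0$ with the following property. Let $R\ge R_0$, $R^{1/2}\le\theta\le R$ and $H=\theta/R^2$. Let $d\in C^3(\R^n)$ satisfy
$$
|\nabla d|\le\Lambda,\quad |D^2d|\le\Lambda H,\quad |D^3d|\le\Lambda H/R\ \mbox{ in }\R^n,\qquad |\nabla d|=1,\quad \Delta d\ge H/\Lambda\ \mbox{ in }B_{4R}.
$$
If $u\in\cS$ is positive on $\{d>-\theta/\Lambda\}\cap(B_{4R}\setminus B_R)$, then $u$ is positive on $\{d\ge0\}\cap B_R$.
\end{lemma}

\begin{proof}
Constants may depend on $\Lambda$. Note that $H^2$ and $e^{-cR}$ are $O(H/R)$, and that $H\ge\theta^{-3}$. Put
$$
\Phi_s=g(d-s)+\xi(d-s)\,\Delta d,\qquad s\in\R .
$$

\underline{Claim I}. $T\Phi_s-\Phi_s=\sigma\Delta d+O(H/R)$ in $\overline B_{2R}$, uniformly in $s$.

The bounds on $d$ are unchanged by adding a constant, so we take $s=0$. Let $x\in B_{4R}$ and $\nu=\nabla d(x)$. By Taylor's formula,
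$$
g^2(d(x+z))=g^2(d(x)+\nu\cdot z)+(gg')(d(x)+\nu\cdot z)\,D^2d(x)[z,z]+O\big(H|z|^3/R+H^2|z|^4\big).
$$
We integrate in $z$, using $|\nu|=1$, $D^2d(x)\nu=0$ and the rotation invariance of $w$. Together with $\Delta g(d)=g''(d)+g'(d)\Delta d$ and the equation for $g$, this gives
$$
\mu N(g(d))-\cL g(d)=F(d)\Delta d+O(H/R)\qquad\mbox{in }B_{4R}.
$$
The left-hand side is bounded on $\R^n$. Convolve it with $G$ at a point $x\in\overline B_{2R}$. The exterior of $B_{4R}$ contributes $O(e^{-cR})$. In the main term, replace $d$ by its tangent affine function at $x$, and $\Delta d$ by $\Delta d(x)$. This costs $O(H^2+H/R)$, so
$$
Tg(d)-g(d)=(G_1*F)(d)\,\Delta d+O(H/R).
$$
Next, $\mu N(\Phi_0)-\mu N(g(d))=\cB_{g(d)}\big(\xi(d)\Delta d\big)+O(H^2)$. Since $g$ and $\xi$ are Lipschitz, the same replacement gives
$$
T\Phi_0-Tg(d)=(\cP\xi)(d)\,\Delta d+O(H/R).
$$
Adding these two formulas and using Lemma \ref{corr}, we obtain the claim.

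\medskip
\underline{Claim II}. $\Phi_s<u$ in $\overline B_{3R}\setminus B_{2R}$ for all $s\ge s_0:=-\theta/(4\Lambda)$.

We have $\xi\le-\sigma/2$ outside a compact interval, on which $g$ is bounded away from $1$. So, for large $R$, $\Phi_s\le1-\sigma H/(2\Lambda)$ in $B_{4R}$. Let $x$ be a point of the annulus. If $d(x)\ge-\theta/(2\Lambda)$, then $u>0$ in $B_{\theta/(2\Lambda)}(x)$, and Lemma \ref{decay} gives $u(x)\ge1-C\theta^{-4}>\Phi_s(x)$. Otherwise $d(x)-s\le-\theta/(4\Lambda)$. Then Lemma \ref{decay}, applied to $-g$, gives $\Phi_s(x)\le-1+C\theta^{-4}-\sigma H/(2\Lambda)<-1$.

\medskip
\underline{Claim III}. $\Phi_{s_0}<u$ in $\overline B_{3R}$.

For large $s$ we have $\Phi_s<-1$ in $\overline B_{3R}$. If the claim is false, then for some $s\ge s_0$ we have $\Phi_s\le u$ in $\overline B_{3R}$, with equality at a point $x_0$. By Claim II, $x_0\in B_{2R}$. In $B_{3R}$ the function $\Psi=\max(\Phi_s,-1)$ satisfies $\Psi\le u$ and $0\le\Psi-\Phi_s\le CH$. Moreover, $f_a,f_b\ge-CH$ on $[-1-CH,1]^2$. Hence, for $x,y\in B_{3R}$,
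$$
f(u(x),u(y))\ge f(\Psi(x),\Psi(y))\ge f(\Phi_s(x),\Phi_s(y))-CH^2 .
$$
Together with Claim I, this gives
$$
u(x_0)=Tu(x_0)\ge T\Phi_s(x_0)-CH^2-Ce^{-cR}\ge u(x_0)+\sigma H/\Lambda-CH/R,
$$
which is impossible for large $R$.

\medskip
On $\{d\ge0\}\cap B_R$ we now have $u>g(\theta/(4\Lambda))-CH>0$.
\end{proof}

\subsection{Blow-down limits}

In this subsection $u$ satisfies (\ref{mon}). Given arbitrary points $x_k$ and radii $R_k\to\infty$, put $u_k(y)=u(x_k+R_ky)$. Along a subsequence, the functions $\dist(\cdot,\{\pm u_k\le0\})$ converge locally uniformly to functions $D^\pm$ with values in $[0,+\infty]$. We call the pair of disjoint open sets $E^\pm=\{D^\pm>0\}$ a {\it blow-down limit}. Then:
\begin{itemize}
\item $D^\pm$ is the distance to the complement of $E^\pm$;
\item on each compact subset of $E^\pm$, we have $\pm u_k>0$ for large $k$;
\item $U=\R^n\setminus(E^+\cup E^-)$ consists of the limits of zeros of $u_k$.
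\end{itemize}
The function $-u(x',-x_n)$ also satisfies (\ref{mon}), so it suffices to prove statements for $E^+$.

\begin{corollary}\label{touch}
Let $V$ be an open set with smooth boundary near $y\in\partial V$, and let $d_V$ be the signed distance to $\partial V$, positive in $V$. If $V\subset E^+$ near $y$ and $\Delta d_V(y)>0$, then $y\in E^+$.
\end{corollary}

\begin{proof}
Pushing $\partial V$ inwards by a fourth order perturbation, we may assume that $\overline V\setminus\{y\}\subset E^+$ near $y$. Choose $\rho$, and then $\kappa$, so small that $d_V$ is smooth with $\Delta d_V>0$ on $\overline B_{4\rho}(y)$, and
$$
\{d_V\ge-2\kappa\}\cap\big(\overline B_{4\rho}(y)\setminus B_\rho(y)\big)\subset E^+ .
$$
Extend $d_V+\kappa$ to $\R^n$ with bounded derivatives, and rescale it by $R_k$. Lemma \ref{barrier}, with $R=\theta=\rho R_k$ and a fixed large $\Lambda$, shows that $u_k>0$ in a fixed neighbourhood of $y$ for large $k$.
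\end{proof}

We use standard facts on sets of finite perimeter from \cite{Gi,Ma}. A set $A$ is {\it outward minimizing} if $\Per(A;B)\le\Per(V;B)$ for every ball $B$ and every $V\supset A$ with $V\setminus A\Subset B$.

\begin{lemma}\label{outward}
The sets $E^\pm$ are outward minimizing. Moreover, if $x\notin E^\pm$, then
\begin{equation}\label{dens}
|B_r(x)\setminus E^\pm|\ge c_nr^n\qquad\mbox{for all }r>0 .
\end{equation}
\end{lemma}

\begin{proof}
By the coarea formula, the closed set $A=\{D^+\ge\varepsilon\}$ has locally finite perimeter for almost every $\varepsilon>0$. Fix such an $\varepsilon$, and fix $r,\gamma>0$. Let $V$ minimize
$$
\Per(V;B_{2r})+\gamma|V\setminus A|\qquad\mbox{among all sets with}\quad A\subset V\subset A\cup B_r .
$$
We claim that $|V\setminus A|=0$. Suppose not, and let $K$ be the support of Lebesgue measure restricted to $V\setminus A$. Then $K$ is compact and $K\not\subset A$.

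Observe that $K\setminus A\subset B_r$. Indeed, near a point of $\partial B_r\setminus A$ we can remove from $V$ a small cap of $B_r$ cut off by a hyperplane. This does not increase the perimeter, so by minimality $V$ has zero measure in the cap.

Choose $\varepsilon'$ with $\min_KD^+<\varepsilon'<\varepsilon$. The distance from $K$ to $\{u_k(\cdot+te_n)\le0\}$ is continuous in $t$. It is less than $\varepsilon'$ at $t=0$ for large $k$, and it tends to infinity as $t\to+\infty$ by (\ref{mon}). So it equals $\varepsilon'$ for some $t_k>0$. Along a subsequence, the functions $u_k(\cdot+t_ke_n)$ define another blow-down limit $\tilde E^+$, for which
$$
\tilde D^+\ge D^+,\qquad \min_K\tilde D^+=\varepsilon' .
$$
Take $x\in K$ and $y\notin\tilde E^+$ with $|x-y|=\varepsilon'$. Then $x\notin A$, so $x\in B_r$. Near $x$, therefore, the set $V$ minimizes $\Per+\gamma|\cdot|$ without constraint, and $K$ is its support.

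The ball $B_{\varepsilon'}(y)$ does not meet $K$. Hence a tangent cone of $V$ at $x$ is a minimal cone contained in a half-space, and so it is a half-space. By De Giorgi's regularity theorem, $K$ is a smooth domain near $x$ (this use of nearest points is classical, cf.\ \cite{Il}). Its Euler--Lagrange equation is $\Delta d_K=\gamma>0$ on $\partial K$. Since $\tilde D^+\ge\varepsilon'$ on $K$, the translate $\operatorname{int}K+(y-x)$ lies in $\tilde E^+$. Corollary \ref{touch} then gives $y\in\tilde E^+$, a contradiction.

Thus $A$ itself is a minimizer. Letting $\gamma\to0$, we conclude that $A$ is outward minimizing. This property passes to the limit in $L^1_{loc}$, and $A\uparrow E^+$ as $\varepsilon\downarrow0$.

Finally, let $x\notin E^+$. Since $A$ is closed, $v(r)=|B_r(x)\setminus A|$ is positive for all $r>0$. Comparison with $A\cup B_r(x)$ and the isoperimetric inequality give $c\,v^{(n-1)/n}\le2v'$ almost everywhere. So $v(r)\ge c_nr^n$, and (\ref{dens}) follows as $\varepsilon\to0$.
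\end{proof}

To show that $U$ is negligible, we need the energy estimate of Ambrosio and Cabr\'e \cite{AC}. For $v\in\cS$ put
$$
\mathcal E(v)=\tfrac12|\nabla v|^2+\tfrac\mu4(1-v^2)\,w*(1-v^2)\ge0 .
$$

\begin{lemma}\label{energy}
Let $v\in\cS$, $\partial_nv\ge0$ and $v^+=\lim_{t\to+\infty}v(\cdot+te_n)$. Then, for all $x\in\R^n$ and $r\ge1$,
$$
\int_{B_r(x)}\mathcal E(v)\le\int_{B_{2r}(x)}\mathcal E(v^+)+Cr^{n-1}.
$$
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function between $B_r(x)$ and $B_{2r}(x)$. Put $v_t=v(\cdot+te_n)$ and $\eta_t=1-v_t^2$. By (\ref{GP}),
$$
\frac d{dt}\int\chi\,\mathcal E(v_t)=\int\partial_nv_t\,\Big[-\nabla\chi\cdot\nabla v_t+\frac\mu2v_t\big(\chi\,w*\eta_t-w*(\chi\eta_t)\big)\Big].
$$
The square bracket is bounded at a point $y$ by $C|\nabla\chi(y)|+C\int|\chi(y+z)-\chi(y)|\,dw(z)$. The integral of this function is at most $C\|\nabla\chi\|_{L^1}\le Cr^{n-1}$. It remains to integrate in $t$, using $\int_0^\infty\partial_nv_t\,dt\le2$.
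\end{proof}

\begin{lemma}\label{null}
For every blow-down limit, $|U|=0$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be Lebesgue measure restricted to $\{\dist(\cdot,\Gamma)<1\}$. Every $v\in\cS$ with $v(0)=0$ satisfies $|v|<1$. By compactness, $\mathcal E(u)\ge c>0$ on the support of $\mathfrak m$. Since $u^+\equiv1$, Lemma \ref{energy} gives
\begin{equation}\label{upper}
\mathfrak m(B_r(x))\le Cr^{n-1}\qquad (x\in\R^n,\ r\ge1).
\end{equation}
We claim that also
\begin{equation}\label{lower}
\mathfrak m(B_r(x))\ge cr^{n-1}\qquad (x\in\Gamma,\ r\ge1).
\end{equation}

Let $\vartheta_k$ be the infimum of $r^{1-n}\mathfrak m(B_r(x))$ over $x\in\Gamma$ and $1\le r\le k$. It is positive. Suppose that $\vartheta_k\to0$, and choose $x_k\in\Gamma$ and $R_k\in[1,k]$ with $\mathfrak m(B_{R_k}(x_k))\le2\vartheta_kR_k^{n-1}$. Then $R_k\to\infty$. Consider a corresponding blow-down limit; note that $0\in U$.

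Fix $s<1/2$. For large $k$, each ball of radius $sR_k$ centred on $\Gamma$ has $\mathfrak m$-measure at least $\vartheta_k(sR_k)^{n-1}$. So a disjoint family of such balls with centres in $B_{R_k/2}(x_k)$ has at most $2s^{1-n}$ members. Therefore $U\cap B_{1/2}$ can be covered by $2s^{1-n}$ balls of radius $3s$. As $s$ is arbitrary, $|U\cap B_{1/2}|=0$.

Suppose that both $E^+$ and $E^-$ meet $B_{1/2}$. Take two small balls of equal radius, one compactly contained in each of these sets. Every segment joining them and parallel to their line of centres contains a zero of $u_k$. By Fubini's theorem, $\mathfrak m(B_{R_k}(x_k))\ge c'R_k^{n-1}$, which is false for large $k$. Hence one of the sets $E^\pm$ has full measure in $B_{1/2}$. This contradicts (\ref{dens}) at the point $0$, and proves (\ref{lower}).

Now, for an arbitrary blow-down limit, (\ref{upper}) and (\ref{lower}) show in the same way that each bounded part of $U$ is covered by $O(s^{1-n})$ balls of radius $3s$.
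\end{proof}

For $x\in\Gamma$ and $r\ge1$, let $\beta(x,r)$ be the least $\theta\ge0$ for which there is a unit vector $\nu$ such that
$$
y\in B_r(x),\quad\pm(y-x)\cdot\nu>\theta\quad\Longrightarrow\quad\pm u(y)>0 .
$$
Denote an optimal vector by $\nu(x,r)$, and put $\bar\beta(r)=\sup_{x\in\Gamma}\beta(x,r)\le r$.

We recall the Bernstein theorem of Simons and De Giorgi \cite[Chapter 17]{Gi} in the following form. {\it If $n\le8$, $E$ has locally minimal perimeter in $\R^n$, and $E+te_n\subset E$ for all $t>0$, then, up to a null set, $E$ is empty, the whole space or a half-space.} (Monotonicity is needed only for $n=8$. There a tangent cone at infinity is smooth outside its vertex, and the vertical component of its normal is a Jacobi field of constant sign, homogeneous of degree zero. Integration over the link shows that each component of the cone is flat or is a vertical cylinder, and a cylinder which is smooth outside the vertex is flat.)

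\begin{proposition}\label{flat}
If $n\le8$, then $\bar\beta(r)=o(r)$ as $r\to\infty$.
\end{proposition}

\begin{proof}
Take any $x_k\in\Gamma$, $R_k\to\infty$ and a corresponding blow-down limit. By Lemmas \ref{outward} and \ref{null}, both $E^+$ and its complement are outward minimizing. The inequality
$$
\Per(V\cup E^+;B)+\Per(V\cap E^+;B)\le\Per(V;B)+\Per(E^+;B)
$$
then shows that $E^+$ has locally minimal perimeter. It is monotone in the direction $e_n$. Since $0\in U$, (\ref{dens}) shows that neither $E^+$ nor $E^-$ has full measure near $0$. So $E^+$ is, up to a null set, a half-space with $0$ on its boundary. By (\ref{dens}) again, $E^+$ and $E^-$ contain the two open half-spaces. Therefore $\beta(x_k,R_k)=o(R_k)$ along the subsequence.
\end{proof}

\subsection{Improvement of flatness}

If $x,y\in\Gamma$ and $B_r(y)\subset B_{r'}(x)$, then
\begin{equation}\label{tilt}
|\nu(y,r)-\nu(x,r')|\le 8\,\big(\beta(y,r)+\beta(x,r')\big)/r .
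\end{equation}
Otherwise $u$ would be both positive and negative at the point at distance $r/2$ from $y$ in the direction of $\nu(y,r)-\nu(x,r')$.

\begin{proposition}\label{improve}
Let $u\in\cS$ and $\Gamma\neq\emptyset$. In any dimension, $\bar\beta(r)=o(r)$ implies $\bar\beta(r)=O(r^{1/2})$.
\end{proposition}

\begin{proof}
Suppose not. Then the numbers
$$
M_k=\sup_{r\ge1}\frac{\bar\beta(r)}{r^{1/2}+r/k}\le k
$$
tend to infinity. Choose $x_k\in\Gamma$ and $R_k\ge1$ with $\theta_k:=\beta(x_k,R_k)\ge\frac12M_k(R_k^{1/2}+R_k/k)$. Since $\theta_k\le R_k$, we have $R_k\to\infty$. Thus $\varepsilon_k:=\theta_k/R_k\to0$, $\theta_k\ge R_k^{1/2}$ for large $k$, and
\begin{equation}\label{scales}
\bar\beta(sR_k)\le2\max(s^{1/2},s)\,\theta_k\qquad\mbox{whenever }sR_k\ge1 .
\end{equation}
For each $k$ we choose coordinates in which $x_k=0$ and $\nu(x_k,R_k)=e_n$.

\medskip
\underline{Step I: compactness}. Fix $K\ge1$ and $s\in(0,1]$. Summing (\ref{tilt}) over dyadic scales and using (\ref{scales}), we obtain, for large $k$ and $y\in\Gamma\cap B_{KR_k}$,
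$$
|\nu(0,KR_k)-e_n|\le C\varepsilon_k\log2K,\qquad|\nu(y,sR_k)-e_n|\le C\varepsilon_k(s^{-1/2}+\log2K).
$$
The first estimate shows that, in $B_{KR_k}$, we have $\pm u>0$ for $\pm y_n>C\theta_kK\log2K$. The second shows that two points $y,\tilde y\in\Gamma\cap B_{KR_k}$ with $|y'-\tilde y'|\le sR_k/2$ satisfy $|y_n-\tilde y_n|\le C_Ks^{1/2}\theta_k$ for large $k$.

Consequently, along a subsequence, the stretched zero sets $\{(y'/R_k,y_n/\theta_k):y\in\Gamma\cap B_{KR_k}\}$ converge, for all $K$, to parts of the graph of one continuous function $h:\R^{n-1}\to\R$. It satisfies $h(0)=0$ and $h(y')=O(|y'|\log|y'|)$ at infinity. Moreover, for all $K,\kappa>0$ and large $k$,
\begin{equation}\label{graph}
y\in B_{KR_k},\quad\pm\big(y_n-\theta_kh(y'/R_k)\big)>\kappa\theta_k\quad\Longrightarrow\quad\pm u(y)>0 .
\end{equation}

\underline{Step II: $h$ is harmonic}. Suppose that a quadratic polynomial $p$ with $\Delta p<0$ satisfies $p(y_0')=h(y_0')$ and $p>h$ for $0<|y'-y_0'|\le4\rho$, where $\rho\le1$. Choose $\kappa>0$ so that $p\ge h+4\kappa$ for $\rho/2\le|y'-y_0'|\le4\rho$.

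Let $d_k$ be the signed distance to the graph $y_n=\theta_kp(y'/R_k)$, positive above it. On bounded sets,
$$
R_k^{-1}d_k(R_ky)=y_n-\varepsilon_kp(y')+O(\varepsilon_k^2)\qquad\mbox{in }C^3 .
$$
Cut off $d_k-y_n$ outside a large multiple of $B_{R_k}$. Then $d=d_k+\kappa\theta_k$ satisfies the bounds of Lemma \ref{barrier} with $R=\rho R_k$, $\theta=\theta_k$, balls centred at $(R_ky_0',0)$, and some $\Lambda\ge1/\kappa$ independent of $k$.

Let $y$ be a point of the annulus of that lemma with $d(y)>-\kappa\theta_k$. If $|y'-R_ky_0'|\ge R/2$, then $y_n>\theta_k(h(y'/R_k)+\kappa)$. Otherwise $y_n\ge R/2$. In both cases $u(y)>0$ by (\ref{graph}). So the lemma gives $u>0$ at the point $\big(R_ky_0',\theta_k(h(y_0')-\kappa/2)\big)$ for large $k$. This contradicts (\ref{graph}).

Hence $h$ is subharmonic in the viscosity sense. The same argument for $-u(y',-y_n)$ shows that it is superharmonic.

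\medskip
\underline{Step III}. A harmonic function of subquadratic growth is affine. So (\ref{graph}) gives $\beta(x_k,R_k)=o(\theta_k)$, contrary to the definition of $\theta_k$.
\end{proof}

We can now finish the proof of Theorem \ref{T3}. By Propositions \ref{flat} and \ref{improve}, $\bar\beta(r)\le Cr^{1/2}$. Then (\ref{tilt}) shows that, as $r\to\infty$, the vectors $\nu(x,r)$ converge to a unit vector $e$ which does not depend on $x\in\Gamma$, and that $|\nu(x,r)-e|\le Cr^{-1/2}$. Taking $r=1+|y-x|$, we obtain (\ref{holder}), and Lemma \ref{slide} applies. \hfill$\square$

\section{Proof of Theorem \ref{T4}}\label{S6}

We follow the scheme of \cite{AC,GG}. Their Liouville theorem has to be replaced, since the non-local part of $\cL-\cB_u$ has no fixed sign. Call $v\in\cS$ {\it stable} if $\langle\psi,(\cL-\cB_v)\psi\rangle\ge0$ for all $\psi\in H^1(\R^n)$.

\medskip
\underline{Step I: $u$ is stable}. Convolution with $G$ is the inverse of $\cL$ on $L^2$. Its symbol $(|k|^2+\lambda^2)^{-1}(1-\widehat J(k))^{-1}$ is positive and comparable to $(1+|k|^2)^{-1}$. Consider the bounded self-adjoint operator $\mathcal A=G^{1/2}\cB_uG^{1/2}$. The function $\phi=\partial_nu>0$ satisfies $\phi=G\cB_u\phi$. For $\psi\in C_c(\R^n)$ we have $|\psi|\le C\cB_u\phi$, and therefore, for all $j$,
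$$
|\langle G^{1/2}\psi,\mathcal A^jG^{1/2}\psi\rangle|=|\langle\psi,(G\cB_u)^jG\psi\rangle|\le C\langle|\psi|,\phi\rangle .
$$
So the spectral measure of $G^{1/2}\psi$ is supported in $[-1,1]$. These vectors are dense. Hence $\|\mathcal A\|\le1$, which gives stability.

\medskip
\underline{Step II}. {\it Let $v\in\cS$ be stable and non-constant, with $\int_{B_r(x)}|\nabla v|^2\le Cr^2$ for all $x$ and all $r\ge1$. Then $v=g(e\cdot x-t_0)$.}

Let $\psi\not\equiv0$ be a directional derivative of $v$, and put $\zeta=G*\cB_v|\psi|$. Then $\zeta>0$, $\zeta\ge|\psi|$ and $(\cL-\cB_v)\zeta=-\cB_v(\zeta-|\psi|)$. By Minkowski's inequality, $\int_{B_r(x)}\zeta^2\le Cr^2$ for all $x$. Testing stability with $\chi\zeta$, where $\chi$ is a cut-off function, we get
\begin{multline*}
\int\chi^2\zeta\,\cB_v(\zeta-|\psi|)\le\int|\nabla\chi|^2\zeta^2+\mu\iint\zeta(x)\zeta(x+z)\big(\chi(x+z)-\chi(x)\big)^2dw(z)\,dx\\
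\le C\sup_{y}\int|\nabla\chi(x)|^2\zeta(x+y)^2dx .
\end{multline*}
For the logarithmic cut-off between $B_R$ and $B_{R^2}$, the right-hand side is $O(1/\log R)$. Hence $|\psi|=\zeta>0$.

So every directional derivative of $v$ is either identically zero or nowhere zero. It follows that $v$ is a strictly monotone function of one variable $e\cdot x$. Its limits are constant solutions. Neither of them is $0$, since by Lemma \ref{decay} a solution of one strict sign equals $\pm1$. The uniqueness of $g$ gives the assertion.

\medskip
\underline{Step III}. If $n=2$, Step II applies to $u$, because $\nabla u$ is bounded.

Let $n=3$. The limit $u^+$ is stable and independent of $x_3$. Using the test functions $\psi(x')\chi(x_3/R)$ with $R\to\infty$, we see that it is a stable solution in $\R^2$ for the projection of $w$. This projection satisfies {\bf(W)} and {\bf(R)}. Also $u^+\not\equiv0$, since otherwise $u<0$ and so $u\equiv-1$. By Step II, $u^+$ is $\pm1$ or a planar profile. Since $g'^2$ and $1-g^2$ are integrable, in either case $\int_{B_r(x)}\mathcal E(u^+)\le Cr^2$. Lemma \ref{energy} gives the same bound for $u$, and Step II completes the proof. \hfill$\square$

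\end{document}
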